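\documentclass[12pt,a4paper]{article}
\usepackage[margin=75pt]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rema}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\tE}{\tilde{\mathbb E}}
\newcommand{\V}{\mathcal V}
\newcommand{\tV}{\tilde{\mathcal V}}
\newcommand{\A}{\mathcal A}
\newcommand{\tg}{{\tilde g}}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\p}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Photons and the continuum limit of abelian Hamiltonian lattice gauge theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the full Kogut--Susskind time evolution in three space dimensions, with gauge group $U(1)$ or $\Z_N$, converges to that of the quantized Maxwell field. All real-time vacuum expectation values of smeared fields, and of their exponentials, converge when the lattice spacing and the coupling $g$ tend to zero while the volume and $Ng$ tend to infinity. No relation between these limits is needed. The same estimate shows that at fixed small $g$ and large $Ng$ the ground state is in a Coulomb phase: in every volume and at every nonzero momentum there are two states whose energy is that of a photon, up to a small relative error. For large finite $N$ this establishes the intermediate gapless phase predicted by Horn, Weinstein and Yankielowicz, and so gives a quantum spin system with emergent photons. The proof uses a correlation inequality to relax the Bianchi identity, after which a Peierls argument controls the monopoles in continuous time.
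\end{abstract}

\section{Introduction}

A C*-algebra of fields becomes a physical theory only when it is given a time evolution and a vacuum. For gauge fields on a spatial lattice, both are supplied by the Hamiltonian of Kogut and Susskind \cite{KS}. The operator algebraic study of this Hamiltonian \cite{ASS,BS,GR,vN} aims to remove the lattice and arrive at a local quantum field theory.

The time evolution is the main obstacle. It has been constructed in infinite volume at fixed lattice spacing \cite{GR}, and its continuum limit has been studied in one space dimension \cite{BS}, where there is no magnetic term, and for free scalar fields \cite{MMST}. For abelian groups, van Nuland \cite{vN} built a continuum field algebra by strict deformation quantization and showed that the electric term preserves it. He left open the problem of including the magnetic term in $3+1$ dimensions.

One expects to find the Maxwell field. On a fixed finite lattice this is a harmonic approximation as the coupling $g$ tends to zero, but the approximation need not be uniform in the size of the lattice. A compact gauge field has monopoles, and in $2+1$ dimensions these give the photon a mass however small $g$ is, as was proved for the Villain action in \cite{GM}. For four-dimensional Euclidean lattice models, Guth \cite{Guth} and Fr\"ohlich and Spencer \cite{FS} proved the existence of a Coulomb phase, the latter also for $\Z_N$ with $N$ large. Euclidean continuum limits were obtained by Gross \cite{Gross} and Driver \cite{Driver}. These results do not cover the Hamiltonian. As the time step goes to zero, so does the inverse coupling of the spatial plaquettes, and the model leaves the range of the Euclidean estimates. In continuous time, Borgs \cite{Borgs} established the confining phase and the frozen phase of finite groups. We know of no proof that the Kogut--Susskind ground state has a photon.

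This paper gives such a proof and takes the continuum limit of the full time evolution. Theorem \ref{thm:limit} shows that the real-time vacuum correlations converge to those of the Maxwell field, however slowly $g$ tends to zero compared with the lattice spacing and the volume. The limit is the vacuum representation of a Poincar\'e covariant local net of C*-algebras. Theorem \ref{thm:photon} keeps $g$ fixed and finds the photon at all momenta, with bounds independent of the volume.

Both theorems also hold when $U(1)$ is replaced by $\Z_N$, provided $Ng$ is large. The model is then a quantum spin system with finite-dimensional spins and finite-range interactions. That it has a photon phase between its confining and frozen phases was predicted in 1979 by Horn, Weinstein and Yankielowicz \cite{HWY}; see also \cite{EPS}, and \cite{GLS,Y} for recent numerical work on the Euclidean model. In condensed matter physics such a ground state is called a $U(1)$ spin liquid \cite{HFB}. We are not aware of an earlier rigorous construction of one in a Hamiltonian with finite-dimensional spins.

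Our key estimate says that Maxwell's equations hold in mean square, up to an error that is small on all large scales at once. To prove it we cut time into short intervals and replace the Bianchi identity by a weak quadratic penalty. A correlation inequality shows that this can only increase the error. The penalty is weak enough to make the cells almost independent, yet strong enough to keep the monopole loops small.

Several ingredients come from earlier work. Comparison with a short-range monopole gas goes back to \cite{Guth}, and combining self-duality with correlation inequalities to \cite{EPS}. Our inequality is proved by the replica method of \cite{Ginibre,MMP}, with a decomposition into cosets as in \cite{RS}. The expansion into open and closed sites is of the type used in \cite{ES}. We obtain Gaussianity from shift invariance, as in \cite{Gross,Driver}, and reach real time through energy bounds of the kind used in \cite{GJ}.

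The results have two limitations. At fixed $g$ we determine the large-scale theory only up to a small error. Also, our continuum algebra is generated by smeared fields, and we make no claim that the particular inductive limit algebra of \cite{vN} is invariant.

Section \ref{sct:2} defines the lattice and continuum systems and sets up two path integrals. Section \ref{sct:3} states and proves the theorems, with the key estimate occupying \S\ref{sct:relax} and \S\ref{sct:peierls}. Section \ref{sct:outlook} lists the remaining questions.

\paragraph{Notation}
The letters $C,c$ denote positive constants that may change from line to line. They never depend on $a,L,g,N$. Norms without a subscript are $\ell^2$ or $L^2$ norms, and a dot is a time derivative. For a time-dependent $h$ we put $\norm{h}_1^2:=\norm h^2+\norm{\dot h}^2$. For $s>0$ we define
\[
U_s(y):=\frac{1-\cos sy}{s^2},\qquad U_0(y):=\frac{y^2}2 .
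\]
Other expressions containing a vanishing parameter are likewise read as limits.

\section{Lattice systems and the continuum system}\label{sct:2}

\paragraph{Lattices}
Space is the torus $\Lambda=(\Z/L\Z)^3$ with $L\ge3$. An edge $e$ is labelled by its base point and direction, and a plaquette $p$ by its base point and normal. Functions on edges or on plaquettes are thus vector fields on $\Lambda$. We write $d$ for the coboundary (gradient, curl or divergence), $d^*$ for its adjoint, and $\nabla$ for the forward differences of all components. Then $\Delta:=\nabla^*\nabla=dd^*+d^*d$. A function has \emph{mean zero} if each of its components sums to zero over $\Lambda$.

\subsection{The Hamiltonian}

Let $N\in\{2,3,\dots,\infty\}$ and $\alpha:=2\pi/N$. The gauge group is $G:=\alpha\Z/2\pi\Z$ if $N<\infty$ and $G:=\R/2\pi\Z$ if $N=\infty$. Given a coupling $g>0$, put
\[
\tg:=\alpha/g,\qquad \gamma:=\max(g,\tg).
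\]
We always assume $\gamma\le1$. The Hilbert space consists of the square-integrable functions of $\theta=(\theta_e)$, $\theta_e\in G$. The characters $e^{i\p n\theta}$ form an orthonormal basis, where the electric fluxes $n_e$ are integers modulo $N$. Functions of $n$ act diagonally in this basis. The Kogut--Susskind Hamiltonian and the electric and magnetic fields are
\begin{gather*}
H:=\sum_eU_\tg(gn_e)+\sum_pU_g\big((d\theta)_p/g\big),\\
E_e:=U_\tg'(gn_e),\qquad B_p:=g^{-1}\sin(d\theta)_p .
\end{gather*}
For $U(1)$ this reads $H=\frac{g^2}2\sum n_e^2+g^{-2}\sum(1-\cos(d\theta)_p)$ and $E_e=gn_e$. For finite $N$ it is the $\Z_N$ Hamiltonian of \cite{HWY}, up to normalization. We abbreviate $E(b):=\sum b_eE_e$ and $B(b):=\sum b_pB_p$.

By the Perron--Frobenius theorem $H$ has a unique normalized ground state $\Omega>0$. We denote its energy by $\lambda_0$ and set $K:=H-\lambda_0$. By uniqueness, $\Omega$ is invariant under gauge transformations, lattice symmetries and $\theta\mapsto-\theta$. It is a multiple of $\lim_{t\to\infty}e^{-tK}1$. Hence its Fourier coefficients $\hat\Omega(n)$ are nonnegative, and vanish unless $n$ is in the range of $d^*$ on integer-valued functions modulo $N$.

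\subsection{Two path integrals}

By a \emph{walk with step $s$} we mean the process on $\R$ that jumps by $+s$ and by $-s$ at rate $1/(2s^2)$ each, or Brownian motion if $s=0$. Its characteristic function at time $t$ is $e^{-tU_s}$. Let $\xi_e$ be independent walks with step $\tg$, and $\tilde\xi_p$ independent walks with step $g$, all starting from $0$ at a time $t_-$. Put
\[
\theta(t):=\theta(t_-)+g\xi(t),\qquad n(t):=n(t_-)+g^{-1}d^*\tilde\xi(t).
\]
Let $h=(h^E,h^B)$ be a step function of $t\in[t_-,t_+]$, where $h^E(t)$ is a complex function on edges and $h^B(t)$ one on plaquettes. Define
\[
H(h):=\sum_eU_\tg(gn_e-ih^E_e)+\sum_pU_g\big((d\theta)_p/g-h^B_p\big).
\]
Consider the ordered exponential of $-H(h(t))$, with earlier times on the left. The Feynman--Kac formula expresses its kernel, in the variables $\theta$ and $n$ respectively, as an integral over the above paths with the weights
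\begin{align}
&\exp\Big(\int\p{h^E}{\xi(dt)}-\int\sum_pU_g\big((d\theta)_p/g-h_p^B\big)\,dt\Big),\label{eq:FK1}\\
&\exp\Big(i\int\p{h^B}{\tilde\xi(dt)}-\int\sum_eU_\tg(gn_e-ih_e^E)\,dt\Big).\label{eq:FK2}
\end{align}
Indeed, a jump $\pm\tg$ of $\xi_e$ corresponds to the term $e^{\pm i\alpha n_e}e^{\pm\tg h^E_e}$ of $H(h)$, and a jump $\mp g$ of $\tilde\xi_p$ to the term $e^{\pm i(d\theta)_p}e^{\mp igh^B_p}$.

\begin{lem}\label{lem:apriori}
In the state $\Omega$, the expectations of $1-\cos(d\theta)_p$ and $1-\cos\alpha n_e$ are at most $C\gamma^2$. For real $b$,
\begin{equation}\label{eq:energy}
E(b)\le K+\tfrac12\norm b^2,\qquad B(b)\le K+\tfrac12\norm b^2 .
\end{equation}
\end{lem}
\begin{proof}
Take the trial state $\prod_e(1-|\theta_e|/g)_+$, where $|\theta_e|\le\pi$. On its support each magnetic term is at most $8$. Each factor changes by at most $\tg$ under a shift by $\alpha$, so each electric term has bounded expectation; for $N=\infty$ it equals $3/2$. Thus $\lambda_0\le CL^3$. The first claim follows because all terms of $H$ are nonnegative and $\Omega$ is symmetric.

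For real $b$ there is a real $y_0$ such that
\[
U_s(y)-bU_s'(y)=s^{-2}\big(1-\sqrt{1+s^2b^2}\,\cos s(y-y_0)\big)\ge U_s(y-y_0)-\tfrac12b^2 .
\]
Therefore $H-E(b)\ge H(h)-\frac12\norm b^2$ for a constant $h$ with $h^E$ imaginary and $h^B=0$. Such an $h$ only inserts a phase in \eqref{eq:FK1}. The kernel of $e^{-tH(h)}$ is then dominated by that of $e^{-tH}$, so $H(h)\ge\lambda_0$. For $B(b)$ use a real $h^B$ and \eqref{eq:FK2}.
\end{proof}

Now take the weights with $h=0$, multiply by $e^{(t_+-t_-)\lambda_0}$, and integrate both endpoints against $\Omega$, respectively $\hat\Omega$. This gives probability measures that are consistent as $[t_-,t_+]$ grows. We denote the expectations by $\E$ and $\tE$. A \emph{test function} is a real, bounded, measurable $h=(h^E,h^B)$ with compact support in time. For such $h$ define
\begin{align*}
J(h)&:=\int\p{h^E}{\xi(dt)}+\int\p{h^B}{B}\,dt,&\V(h)&:=\E J(h)^2,\\
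\tilde J(h)&:=\int\p{h^B}{\tilde\xi(dt)}+\int\p{h^E}{E}\,dt,&\tV(h)&:=\tE\tilde J(h)^2 .
\end{align*}

\begin{lem}\label{lem:identity}
Let $h,h_1,\dots,h_m$ be test functions.
\begin{enumerate}
\item[(i)] We have $\V(h)+\tV(h)=c_E\norm{h^E}^2+c_B\norm{h^B}^2$ with $c_E,c_B\in[1-C\gamma^2,1]$. In particular $\V$ and $\tV$ extend to quadratic forms of norm at most $1$ on $L^2$.
\item[(ii)] If $\norm h_\infty\le1$, then $\E\,e^{J(h)+r}=\tE\,e^{i\tilde J(h)+\tilde r}$, where $r$ is real, $|r|,|\tilde r|\le C\norm h^2$, and
\[
\E\big|r+\tfrac12\norm{h^B}^2\big|+\tE\big|\tilde r-\tfrac12\norm{h^E}^2\big|\le C\gamma\norm h^2 .
\]
In particular $\E\,e^{J(h)}\le e^{C\norm h^2}$.
\item[(iii)] Put $\Phi(h):=iE(h^E)+B(h^B)$. If the time support of each $h_j$ precedes that of $h_{j+1}$, then
\[
\E\prod_jJ(h_j)=\int\p\Omega{\Phi(h_1(t_1))e^{-(t_2-t_1)K}\Phi(h_2(t_2))\cdots\Phi(h_m(t_m))\Omega}\,dt_1\cdots dt_m .
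\]
\end{enumerate}
\end{lem}
\begin{proof}
By approximation it suffices to treat step functions. Compute the expectation in $\Omega$ of the ordered exponential of $\lambda_0-H(h(t))$ from \eqref{eq:FK1} and from \eqref{eq:FK2}. This gives the identity in (ii), with
\begin{align*}
r&=\int\sum_p\Big(-\cos(d\theta)_p\,U_g(h^B_p)+B_p\big(g^{-1}\sin gh_p^B-h_p^B\big)\Big)dt,\\
\tilde r&=\int\sum_e\Big(\cos(\alpha n_e)\,\tg^{-2}(\cosh\tg h_e^E-1)+iE_e\big(\tg^{-1}\sinh\tg h^E_e-h_e^E\big)\Big)dt .
\end{align*}
The bounds follow from Taylor's formula, $|gB_p|,|\tg E_e|\le1$ and Lemma \ref{lem:apriori}. Replacing $h$ by $sh$ and comparing the terms of order $s^2$ gives (i), with $c_E$ and $c_B$ the expectations of the two cosines. For (iii), take $h=\sum s_jh_j$ and differentiate the ordered exponential and $\E\,e^{J(h)+r}$ once in each $s_j$ at zero. The variable $r$ does not contribute, being a sum of terms that each depend on a single $s_j$ and are $O(s_j^2)$.
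\end{proof}

\begin{rema}\label{rema:dual}
Let $N<\infty$. Regard the plaquettes as the edges of the dual lattice, whose curl is $d^*$, and write $\alpha n=d^*\tilde\theta$. Then $\tilde\theta$ has increments $\tg\tilde\xi$, and $U_\tg(gn_e)=U_\tg((d^*\tilde\theta)_e/\tg)$. The function $\hat\Omega(d^*\tilde\theta/\alpha)$ is a nonnegative eigenvector, hence the ground state, of the Hamiltonian on the dual lattice with coupling $\tg$. Thus $(\tE,\tilde J)$ is $(\E,J)$ with $g\leftrightarrow\tg$ and $h^E\leftrightarrow h^B$. This is the self-duality of \cite{HWY}.
\end{rema}

\paragraph{Hodge decomposition}
Let $h\in L^2$ have mean zero at all times. Put $y:=(\Delta-\partial_t^2)^{-1}h$ and
\[
A:=d^*y^B-\dot y^E,\qquad\phi:=d^*y^E,\qquad u:=dy^E-\dot y^B,\qquad v:=dy^B .
\]
Then $h$ is the orthogonal sum of
\begin{equation}\label{eq:Hodge}
Ph:=(\dot A+d\phi,\ dA)\qquad\text{and}\qquad P^\perp h:=(d^*u,\ \dot u+d^*v).
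\end{equation}
With $[u,v]^2:=\norm{\nabla u}_1^2+\norm{\dot u}_1^2+\norm{\nabla v}_1^2+\norm{\dot v}_1^2$, Fourier transformation gives
\begin{equation}\label{eq:potentials}
[u,v]+[A,\phi]\le C\norm h_1 .
\end{equation}

\subsection{The continuum system}

Let $\Omega_0$ and $K_0$ be the Fock vacuum and the Hamiltonian of the free Maxwell field. In the Coulomb gauge its potential $\mathbf A$ has two-point function $P_T\,e^{-it|k|}/(2|k|)$, with $P_T$ the transverse projection. We use the sign convention $\mathbf E=\partial_t\mathbf A$, $\mathbf B=\operatorname{curl}\mathbf A$. For $\varphi=(\varphi^E,\varphi^B)\in C_c^\infty(\R^4;\R^6)$ we write $F_0(\varphi):=\mathbf E(\varphi^E)+\mathbf B(\varphi^B)$.

The unitaries $e^{iF_0(\varphi)}$ generate the Weyl C*-algebra of the Maxwell field. It is invariant under the Poincar\'e group, carries the usual local net, and is a strict deformation quantization of its classical counterpart \cite{BHR}.

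On a lattice of spacing $a$ we put $K_a:=K/a$. For $f\in C_c^\infty(\R^3;\R^6)$ and $aL$ large, let $f(a\,\cdot)$ be the function on edges and plaquettes obtained by evaluating $f$ at $a$ times the base point, taken in $[-L/2,L/2)^3$. The smeared fields are
\begin{gather*}
F_a(f):=a\,E\big(f^E(a\,\cdot)\big)+a\,B\big(f^B(a\,\cdot)\big),\\
F_a(\varphi):=\int e^{itK_a}F_a(\varphi(t,\cdot))e^{-itK_a}\,dt .
\end{gather*}
They are gauge invariant and self-adjoint. For $N=\infty$ this uses that $[H,E_e]$ is bounded, so that $F_a(\varphi)$ is a bounded perturbation of a real combination of the $E_e$. All these operators preserve the smooth functions of $\theta$.

\section{The continuum limit and the Coulomb phase}\label{sct:3}

We can now state the two results of this paper.

\begin{thm}\label{thm:limit}
Take any sequence of parameters $(a,L,g,N)$, with $N=\infty$ allowed, along which
\[
a\to0,\qquad aL\to\infty,\qquad g\to0,\qquad Ng\to\infty .
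\]
Then for all $m$ and all $\varphi_1,\dots,\varphi_m\in C_c^\infty(\R^4;\R^6)$,
\begin{align}
\p\Omega{F_a(\varphi_1)\cdots F_a(\varphi_m)\Omega}&\to\p{\Omega_0}{F_0(\varphi_1)\cdots F_0(\varphi_m)\Omega_0},\label{eq:Wightman}\\
\p\Omega{e^{iF_a(\varphi_1)}\cdots e^{iF_a(\varphi_m)}\Omega}&\to\p{\Omega_0}{e^{iF_0(\varphi_1)}\cdots e^{iF_0(\varphi_m)}\Omega_0}.\label{eq:Weyl}
\end{align}
\end{thm}

Conjugation by $e^{itK_a}$ translates $\varphi$ in time. The theorem therefore includes convergence of the matrix elements of $e^{itK_a}$ to those of $e^{itK_0}$, between all vectors that products of fields create from the vacuum. The group $U(1)^n$ of \cite{vN} is covered by taking tensor products.

\begin{thm}\label{thm:photon}
There is a $\gamma_0>0$ such that the following holds whenever $g\le\gamma_0$ and $Ng\ge2\pi/\gamma_0$. Put $\eta:=\gamma^{1/12}$.
\begin{enumerate}
\item[(i)] Let $L\ge3$, and let $b$ be a complex function on plaquettes with $\norm b=1$ and $dd^*b=\omega^2b$, $\omega>0$. Let $\mu_b$ be the spectral measure of $K$ in the vector $B(b)\Omega$, and put $I:=[(1-\eta)\omega,(1+\eta)\omega]$. Then
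\[
\Big|\mu_b(I)-\frac\omega2\Big|\le C\eta\omega,\qquad\int_{\R\setminus I}\frac{d\mu_b(\lambda)}\lambda\le C\eta .
\]
\item[(ii)] Let $N<\infty$. In any weak-* limit of the ground states as $L\to\infty$, the spectrum of the GNS Hamiltonian meets $[\lambda/2,3\lambda]$ for every $\lambda\in(0,1]$. In particular there is no gap.
\end{enumerate}
\end{thm}

In the harmonic approximation $\mu_b$ would be $\frac\omega2\delta_\omega$. For each momentum $k\ne0$, part (i) applies to a two-dimensional space of plane waves $b$, with $\omega(k)^2=4\sum_j\sin^2(k_j/2)$. So $K$ has at least two independent gauge invariant eigenvectors with momentum $k$ and energy in $I$. For large finite $N$ the allowed couplings form an interval around the self-dual point $g^2=2\pi/N$.

From now on $\gamma\le\gamma_0$, with $\gamma_0$ sufficiently small. Both theorems rest on the following mean square form of Maxwell's equations.

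\begin{prop}\label{prop:key}
If $h$ has mean zero and $\norm h_1<\infty$, then
\[
\V(P^\perp h)+\tV(Ph)\le C\gamma^{1/2}\norm h_1^2 .
\]
\end{prop}

We first draw the consequences, in Propositions \ref{prop:photon}, \ref{prop:Gauss} and \ref{prop:real}. The proof of Proposition \ref{prop:key} follows in \S\ref{sct:relax} and \S\ref{sct:peierls}.

\subsection{Photons, Gaussianity and real time}

\begin{prop}\label{prop:photon}
\emph{(Photons)} Statements (i) and (ii) of Theorem \ref{thm:photon} hold.
\end{prop}
\begin{proof}
By Lemma \ref{lem:identity}(i) and Proposition \ref{prop:key}, $\V(Ph)$ differs from $\norm{Ph}^2$ by at most $C\gamma^{1/2}\norm h_1^2$. Since $\V^{1/2}$ is a seminorm, another use of that proposition gives
\begin{equation}\label{eq:cov}
\big|\V(h)-\norm{Ph}^2\big|\le C\gamma^{1/4}\norm h_1^2 .
\end{equation}
As $H$, $B_p$ and $\Omega$ are real, $\mu_b=\mu_{\operatorname{Re}b}+\mu_{\operatorname{Im}b}$, and we may assume that $b$ is real. The vector $B(b)\Omega$ is odd in $\theta$, so the support of $\mu_b$ does not contain $0$. Put $dm:=2\lambda^{-1}d\mu_b$. Apply \eqref{eq:cov} to $h=(0,\chi(t)b)$, and let $|\hat\chi|^2$ concentrate at frequencies $\pm k_0$. This gives
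\[
\Big|\int\frac{\lambda^2}{\lambda^2+k_0^2}\,dm(\lambda)-\frac{\omega^2}{\omega^2+k_0^2}\Big|\le C\gamma^{1/4}(1+k_0^2).
\]
We use this for $k_0=0,\omega,2\omega$, noting that $\omega^2\le12$. The first choice shows that $m$ has mass $1+O(\gamma^{1/4})$. With $x=\lambda^2/\omega^2$ we have
\[
\frac{(x-1)^2}{(x+1)(x+4)}=\frac14-\frac43\,\frac x{x+1}+\frac{25}{12}\,\frac x{x+4}.
\]
This function vanishes at $\lambda=\omega$, so its integral against $m$ is $O(\gamma^{1/4})$. Outside $I$ it is at least $c\eta^2$. Hence $m(\R\setminus I)\le C\gamma^{1/4}\eta^{-2}=C\eta$ and $m(I)=1+O(\eta)$, which is (i).

Let $\mu_p$ be the spectral measure of $K$ in $B_p\Omega$. By symmetry, $3L^3\mu_p$ is the sum of the $\mu_b$ over any orthonormal basis. For large $L$, at least $c\lambda^3L^3$ momenta have $\omega(k)\in[\lambda,2\lambda]$. So (i) gives $\mu_p([\lambda/2,3\lambda])\ge c\lambda^4$. For finite $N$, the time evolution of $B_p$ converges in norm as $L\to\infty$ \cite[\S6.2.1]{BR}. Along a convergent sequence of states the Fourier transforms of the $\mu_p$ therefore converge, and $\mu_p$ tends weakly to the corresponding spectral measure of the GNS Hamiltonian. The lower bound survives because the interval is closed.
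\end{proof}

In the next two propositions, limits are taken along a sequence as in Theorem \ref{thm:limit}, so that $\gamma\to0$. For $h\in C_c^\infty(\R^4;\R^6)$ define the lattice test function $h_a(t):=a^2h(at,a\,\cdot)$. We also write $P$ for the continuum version of \eqref{eq:Hodge}.

\begin{prop}\label{prop:Gauss}
\emph{(Gaussianity)} The joint moments of the variables $J(h_a)$ converge to those of the centred Gaussian field with covariance $P$.
\end{prop}
\begin{proof}
By polarization it suffices to treat a single $h$. We have $\norm{h_a}\to\norm h$ and $\norm{\dot h_a}=O(a)$, and the spatial mean of $h_a$ has norm $O((aL)^{-3/2})$. Subtract this mean and apply $P$, and call the result $h'_a$.

After rescaling, the Fourier multiplier of the lattice $P$ is bounded by $1$ and converges to the continuum multiplier locally uniformly away from the origin. The Fourier transforms of the $h_a$ converge locally uniformly, and their $L^2$ tails are uniformly small because $h$ is smooth. Convergence of Riemann sums gives $\norm{h_a'}\to\norm{Ph}$. Moreover,
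\[
\norm{h_a'}_\infty^2\le\norm{h_a'}\,\norm{\dot h_a'}=O(a).
\]
Restrict $h_a'$ to a long time interval, to get a test function $h_a''$ with $\norm{h_a''-h_a'}\le a$. Lemma \ref{lem:identity}(i) and Proposition \ref{prop:key} give
\[
\V(h_a-h_a'')\to0,\qquad\tV(h_a'')\to0 .
\]
Fix $s\in\R$ and apply Lemma \ref{lem:identity}(ii) to $sh_a''$. The right side of the identity is $\exp(\frac12s^2\norm{h_a''^E}^2)+o(1)$. Since $e^{sJ(h_a'')}$ is bounded in $L^2$, the left side is $\exp(-\frac12s^2\norm{h_a''^B}^2)\,\E\,e^{sJ(h_a'')}+o(1)$. Hence
\[
\E\,e^{sJ(h_a'')}\to\exp\big(\tfrac12s^2\norm{Ph}^2\big).
\]
So $J(h_a'')$, and with it $J(h_a)$, converges in law to the required Gaussian. The exponential bound in Lemma \ref{lem:identity}(ii), applied to $\pm h_a$, gives convergence of the moments.
\end{proof}

\begin{prop}\label{prop:real}
\emph{(Real time)} The limits \eqref{eq:Wightman} and \eqref{eq:Weyl} hold.
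\end{prop}
\begin{proof}
One-point functions vanish by symmetry, so let $m\ge2$. Fix spatial test functions $f_1,\dots,f_m$ with supports in a fixed ball. For $a\ge0$, reading $\Omega$ as $\Omega_0$ when $a=0$, define
\[
W_a(w_1,\dots,w_{m-1}):=\p\Omega{F_a(f_1)w_1(K_a)F_a(f_2)\cdots w_{m-1}(K_a)F_a(f_m)\Omega}.
\]
Apply \eqref{eq:energy} with $b$ equal to the electric or magnetic part of $\pm a^2f(a\,\cdot)/\norm f_\infty$, and divide by $a$. This gives $\pm F_a(f)\le C\norm f_\infty(1+K_a)$, and therefore
\begin{equation}\label{eq:W}
|W_a(w_1,\dots,w_{m-1})|\le C\prod_j\norm{f_j}_\infty\prod_j\sup_{\lambda\ge0}(1+\lambda)|w_j(\lambda)|.
\end{equation}
For $a=0$ this is the standard energy bound for free fields.

For test functions with disjoint time supports, \eqref{eq:Hodge} shows that $P$ is the covariance of $(\partial_t\mathbf A,\operatorname{curl}\mathbf A)$, where $\mathbf A$ has covariance $P_T\,e^{-|t||k|}/(2|k|)$. This is the two-point function of $(i\mathbf E,\mathbf B)$ at imaginary times, since $-[K_0,\mathbf A]=i\mathbf E$. By Wick's theorem, Lemma \ref{lem:identity}(iii) and Proposition \ref{prop:Gauss}, we get $W_a\to W_0$ for $w_j(\lambda)=e^{-(t_{j+1}-t_j)\lambda}$, after smearing the times $t_1<\dots<t_m$ over small disjoint intervals. By \eqref{eq:W} these functions of the times are locally equicontinuous, so the smearing can be removed.

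The functions $(1+\lambda)e^{-s\lambda}$ with $s>0$ span a dense subspace of $C_0[0,\infty)$, by uniqueness of the Laplace transform. Hence \eqref{eq:W} gives $W_a\to W_0$ for all Schwartz functions $w_j$.

Let $\varphi_j=\chi_j\otimes f_j$ and $\hat\chi(\lambda):=\int\chi(t)e^{it\lambda}dt$. The multilinear form $W_a$ is the restriction to products of a tempered distribution on $\R^{m-1}$, namely the Fourier transform of the real-time correlation function. The left side of \eqref{eq:Wightman} is the value of this distribution on the Schwartz function
\[
(\lambda_1,\dots,\lambda_{m-1})\mapsto\hat\chi_1(-\lambda_1)\,\hat\chi_2(\lambda_1-\lambda_2)\cdots\hat\chi_m(\lambda_{m-1}).
\]
Expand this function in products of Hermite functions. The coefficients decay faster than any power, so \eqref{eq:W} and dominated convergence prove \eqref{eq:Wightman} for these $\varphi_j$. The expansion also bounds the correlation, uniformly in $a$, by $\prod_j\norm{f_j}_\infty$ times a product of Schwartz seminorms of the $\chi_j$. A general $\varphi_j$ is a rapidly convergent sum of products $\chi\otimes f$ with fixed supports, namely its Fourier series in a large box multiplied by cutoffs. Dominated convergence gives \eqref{eq:Wightman} in general.

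Finally, for self-adjoint $F$ and a vector $\Psi$ in the domain of $F^M$,
\[
\Big\Vert e^{iF}\Psi-\sum_{j<M}\frac{(iF)^j}{j!}\Psi\Big\Vert\le\frac{\norm{F^M\Psi}}{M!}.
\]
Take $F=F_a(\varphi)$, and let $\Psi$ be a fixed polynomial in the fields applied to $\Omega$. By \eqref{eq:Wightman} the right side converges to its Fock space value. That value tends to zero as $M\to\infty$, because vectors with finitely many particles are entire for free fields. We can thus replace the unitaries in \eqref{eq:Weyl} by polynomials, one at a time from the right, with an error that is arbitrarily small in the limit. So \eqref{eq:Weyl} follows from \eqref{eq:Wightman}.
\end{proof}

\subsection{Relaxing the Bianchi identity}\label{sct:relax}

We turn to Proposition \ref{prop:key}. Put
\[
\tau:=\gamma^{1/2},\qquad\text{so that}\quad g,\tg\le\tau^2 .
\]
Let $u$ and $v$ be smooth, compactly supported functions of time, with values in the real functions of mean zero on plaquettes and on cubes. Our goal is
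\begin{equation}\label{eq:goal}
\V\big((d^*u,\dot u+d^*v)\big)\le C\tau[u,v]^2 .
\end{equation}

\paragraph{Time intervals}
Let $u_k,v_k$ be the averages of $u,v$ over $[k\tau,(k+1)\tau)$. Let $f$ be the step function that on this interval equals
\[
f_k^E:=d^*u_k,\qquad f^B_k:=\tau^{-1}(u_k-u_{k-1})+d^*v_k .
\]
By the Poincar\'e inequality in time, $f$ is within $C\tau[u,v]$ of $(d^*u,\dot u+d^*v)$ in $L^2$. By Lemma \ref{lem:identity}(i) it suffices to bound $\V(f)$.

Let $\E^T$ be the normalized path integral \eqref{eq:FK1} with $h=0$ on $[0,T\tau]$, started at $\theta=0$ and with a free endpoint. Translate $f$ by a multiple of $\tau$ to the middle of this interval. Then $\E^TJ(f)^2\to\V(f)$ as the integer $T$ tends to infinity, because $e^{-tK}\delta_0$ and $e^{-tK}1$ converge to positive multiples of $\Omega$. So it is enough to show that
\begin{equation}\label{eq:goalT}
\E^TJ(f)^2\le C\tau[u,v]^2
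\end{equation}
when $u_k$ and $v_k$ vanish for $k<L$ and for $k>T-L$.

We may also assume $N<\infty$. Indeed, as $N\to\infty$ at fixed $g,L,T$, the number $\tau$ is eventually constant and the walks converge to Brownian motions by Donsker's theorem. The weight is bounded, and both it and $J(f)$ are continuous at continuous paths. So \eqref{eq:goalT} passes to the limit by Fatou's lemma.

\paragraph{The relaxed model}
Let $\Gamma:=\Lambda\times\{0,\dots,T-1\}$, regarded as a four-dimensional cubical complex with coboundary $D$. Write $U:=U_g$. The relaxed model has three kinds of variables:
\begin{itemize}
\item independent walks $\xi_{e,k}(s)$, $0\le s\le\tau$, with step $\tg$, starting at $0$;
\item numbers $x_{p,k}\in\tg\Z$, with $x_{p,0}=0$;
\item an integer-valued $3$-cochain $q$ on $\Gamma$ with $Dq=0$, the monopole current.
\end{itemize}
The number $gx_{p,k}$ stands for the plaquette angle at time $k\tau$. Let $X$ be the $2$-cochain equal to $x_{p,k}$ on $p\times\{k\}$ and to $\xi_{e,k}(\tau)$ on $e\times[k,k+1]$. We orient the cells so that
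\[
(DX)_{p\times[k,k+1]}=x_{p,k+1}-x_{p,k}-(d\xi_k(\tau))_p,\qquad(DX)_{c\times\{k\}}=(dx_k)_c
\]
for plaquettes $p$ and cubes $c$ of $\Lambda$. Define
\[
Q:=DX-\frac{2\pi}g\,q,\qquad y_{p,k}(s):=x_{p,k}+(d\xi_k(s))_p .
\]
Note that $2\pi/g=N\tg$. Let $\A$ be the abelian group of pairs $(x,q)$, modulo the pairs $(2\pi j/g,Dj)$ with $j$ an integer-valued function on the spatial plaquettes with $k\ge1$. Both $Q$ and the angles $gy\bmod2\pi$ depend only on $\xi$ and the class of $(x,q)$ in $\A$.

Let $\psi$ be the $3$-cochain equal to $-u_{k,p}$ on $p\times[k,k+1]$ and to $\tau v_{k,c}$ on $c\times\{k\}$. Summation by parts and Jensen's inequality give
\begin{equation}\label{eq:psi}
\p{DX}\psi=\sum_k\Big(\p{f_k^E}{\xi_k(\tau)}+\tau\p{f_k^B}{x_k}\Big),\qquad\norm{\nabla_\Gamma\psi}^2\le C\tau^{-1}[u,v]^2,
\end{equation}
where $\nabla_\Gamma$ denotes the differences in all four directions. For a configuration $\zeta=(x,q,\xi)$, $\kappa>0$ and $t\in\R$, put
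\begin{gather*}
\ell(\zeta):=\sum_k\p{f_k^E}{\xi_k(\tau)}-\p Q\psi,\\
w_t(\zeta):=\exp\Big(t\ell(\zeta)-\frac\kappa2\norm Q^2-\sum_{p,k}\int_0^\tau U\big(y_{p,k}(s)-tf^B_{p,k}\big)\,ds\Big).
\end{gather*}
Let $Z_\kappa(t)$ be obtained by summing $w_t$ over $\A$ and averaging over $\xi$. The Gaussian factor and the exponential moments of $\xi$ make this finite and justify the differentiations below. Write $\E_\kappa$ for the expectation defined by $w_0$.

\begin{lem}\label{lem:monotone}
For every $t$, the ratio $Z_\kappa(t)/Z_\kappa(0)$ is nonincreasing in $\kappa$.
\end{lem}
\begin{proof}
The derivative in $\kappa$ is $-\frac12Z_\kappa(0)^{-2}$ times the integral of
\begin{equation}\label{eq:replica}
w_t(\zeta)\,w_0(\zeta')\big(\norm{Q(\zeta)}^2-\norm{Q(\zeta')}^2\big)
\end{equation}
over two independent configurations. We change variables to $\zeta_1:=\zeta+\zeta'$ and $\zeta_2:=\zeta-\zeta'$.

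The group $\A$ is finitely generated, so $\A/2\A$ and the $2$-torsion of $\A$ are finite. Let $b_0$ run over representatives of $\A/2\A$, and let $b_1,b_2$ run over $\A$. The map
\[
(b_0,b_1,b_2)\mapsto(b_0+b_1+b_2,\ b_1-b_2)
\]
covers $\A\times\A$, and every fibre has the size of the $2$-torsion. Fix a representing pair $(x,q)$ for each element of $\A$, and use these for $b_0,b_1,b_2$. Then $\zeta_1=(b_0+2b_1,\xi+\xi')$ and $\zeta_2=(b_0+2b_2,\xi-\xi')$.

For each $(e,k)$, condition on the union of the jump times of $\xi_{e,k}$ and $\xi'_{e,k}$. Each jump belongs to either copy with probability $\frac12$ and has a fair sign. The signs of the jumps of $\xi+\xi'$ and of $\xi-\xi'$ are therefore all independent and fair. Hence, for fixed $b_0$ and fixed jump times, $\zeta_1$ and $\zeta_2$ are integrated independently against the same measure.

The quantities $Q$, $\ell$ and $y$ are additive in $\zeta$. Put
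\[
\beta:=\exp\big(\tfrac12t\ell-\tfrac14\kappa\norm Q^2\big),\qquad\chi_{p,k,s}:=\cos\tfrac12g\big(y_{p,k}(s)-tf^B_{p,k}\big).
\]
By the formula for a sum of two cosines, \eqref{eq:replica} is a positive constant times
\[
\beta(\zeta_1)\beta(\zeta_2)\,\p{Q(\zeta_1)}{Q(\zeta_2)}\,\exp\Big(\frac2{g^2}\sum_{p,k}\int_0^\tau\chi_{p,k,s}(\zeta_1)\chi_{p,k,s}(\zeta_2)\,ds\Big).
\]
Expanding the exponential writes this as a positive superposition of terms $\Theta(\zeta_1)\Theta(\zeta_2)$ with $\Theta$ real. Each such term integrates to a square.
\end{proof}

As $\kappa\to\infty$, only configurations with $Q=0$ remain. For each $\xi$ there is exactly one such element of $\A$, and for it $gy_{p,k}(s)$ is the plaquette angle of the concatenated walk at time $k\tau+s$. Thus $\E_\infty=\E^T$. For $0<\kappa\le\infty$ the function $Z_\kappa$ is even in $t$, and
\[
\frac{Z_\kappa''(0)}{Z_\kappa(0)}=\E_\kappa O^2-\E_\kappa\sum_{p,k}(f^B_{p,k})^2\int_0^\tau\cos gy_{p,k}(s)\,ds,
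\]
where $O:=\ell+\sum f_{p,k}^B\int_0^\tau U'(y_{p,k}(s))\,ds$. When $Q=0$ we have $O=J(f)$. Lemma \ref{lem:monotone} therefore gives, for every $\kappa$,
\begin{equation}\label{eq:comparison}
\E^TJ(f)^2\le\E_\kappa O^2+\E_\kappa\sum_{p,k}(f^B_{p,k})^2\int_0^\tau\big(1-\cos gy_{p,k}(s)\big)\,ds .
\end{equation}
By \eqref{eq:psi}, the leading terms in $O$ cancel:
\begin{equation}\label{eq:O}
O=\tau\sum_{p,k}f^B_{p,k}Y_{p,k}+\frac{2\pi}g\p q\psi,\qquad Y_{p,k}:=\frac1\tau\int_0^\tau U'(y_{p,k}(s))\,ds-x_{p,k}.
\end{equation}

\subsection{A Peierls estimate for the relaxed model}\label{sct:peierls}

We now choose $\kappa:=\tau^2$. We represent $\A$ by the pairs $(x,q)$ with $|x_{p,k}|\le\pi/g$. If $N$ is even, each of the two endpoints gets weight $\frac12$. Then every class has total weight one, and the symmetry $x\mapsto-x$ is kept.

Assign every variable to the base point $z\in\Gamma$ of its cell, and write $|z-z'|$ for the $\ell^\infty$ distance. The size of the variables at and near $z$ is measured by
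\[
\rho_z:=\sum_{e\text{ at }z}\sup_s\xi_e(s)^2+\tau^2\sum_{p\text{ at }z}x_p^2,\qquad
s_z:=\sum_{|z'-z|\le1}\rho_{z'},\qquad\sigma_z:=\sum_{|z'-z|\le2}\rho_{z'}.
\]
The weight factorizes as $w_0=\prod_zW_z$, where
\[
W_z:=m_z\,e^{-\tau^2|Q_z|^2/2},\qquad m_z:=\prod_{p\text{ at }z}\exp\Big(-\int_0^\tau U(y_p(s))\,ds\Big).
\]
The factor $W_z$ depends on $q_z$, and on $x$ and $\xi$ within distance $1$ of $z$.

The function $\sqrt U$ is Lipschitz with constant $1/\sqrt2$, so $|U(x+x')-U(x)|\le\tau U(x)+x'^2/\tau$. Also $U(x)\le x^2/2$ and $\tau^2|(DX)_z|^2\le Cs_z$. Hence there is a constant $C_0$ such that
\begin{equation}\label{eq:logW}
\Big|\log W_z+\tau\sum_{p\text{ at }z}U(x_p)\Big|\le C_0s_z\qquad\text{if }q_z=0 .
\end{equation}
We can therefore write
\begin{equation}\label{eq:split}
W_z=M_z1_{q_z=0}+R_z,\qquad M_z:=\exp\Big(-\tau\sum_{p\text{ at }z}U(x_p)-C_0s_z\Big),\qquad R_z\ge0 .
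\end{equation}

\begin{lem}\label{lem:R}
With $\vartheta(s):=s+\tau(1+s)^4$, we have
\[
\sum_{q_z}\big(1+\tau^{-3}g^{-2}|q_z|^2\big)R_z\le C\,m_z\,\vartheta(s_z).
\]
\end{lem}
\begin{proof}
If $q_z=0$, then $R_z\le W_z\log(W_z/M_z)\le2C_0m_zs_z$ by \eqref{eq:logW}. If $q_z\ne0$, put $r:=\tau|q_z|/g$. Then $r\ge|q_z|/\tau$ and $2\pi r\le Cs_z^{1/2}+\tau|Q_z|$. The second inequality gives $r^8R_z=r^8W_z\le Cm_z(1+s_z)^4$. The first gives
\[
\big(1+\tau^{-3}g^{-2}|q_z|^2\big)r^{-8}\le2\tau^{-5}r^{-6}\le2\tau|q_z|^{-6}.
\]
This is summable over $q_z\neq0$, since $q_z$ has at most four components.
\end{proof}

\paragraph{Clusters}
Expand the product of \eqref{eq:split} over $z$, and call $z$ \emph{open} if the term $R_z$ is chosen. All terms are nonnegative, so this extends $\E_\kappa$ to a joint law of the configuration and the open set. Join two open sites if their distance is at most $2$. The connected components are called \emph{clusters}. For a cluster $S$, let $\bar S$ be the set of sites within distance $1$ of $S$. The sets $\bar S$ are disjoint. Together with the remaining single sites they partition $\Gamma$ into \emph{blocks}.

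The weight $\prod_zM_z$ defines a probability measure $\nu$ for $(x,\xi)$ that is a product over the sites. The current $q$ vanishes off the open set. Each equation in $Dq=0$ involves at most one cluster, so $Dq=0$ holds if and only if it holds for the restriction $q_S$ to every cluster $S$. Consequently, \emph{given the open set, the blocks are independent, and the law of each is invariant under $(x,q,\xi)\mapsto(-x,-q,-\xi)$}. Sites outside the sets $\bar S$ have law $\nu$.

\begin{lem}\label{lem:cluster}
Let $S\subseteq\Gamma$ be connected in the above sense, $z\in S$ and $z'\in\bar S$. Then
\[
\E_\kappa\Big[1_{S\text{ is a cluster}}\,(1+\rho_{z'}^6)\big(1+\tau^{-3}g^{-2}|q_z|^2\big)\Big]\le(C\tau)^{|S|}.
\]
\end{lem}
\begin{proof}
Let $\nu_0$ be defined like $\nu$, but with $C_0$ replaced by $0$. We claim that for every $r$,
\begin{equation}\label{eq:moments}
\norm{\rho_w}_{L^r(\nu_0)}\le C_r\tau\qquad(w\in\Gamma).
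\end{equation}
The cumulant of $\xi_e(\tau)$ of order $2j$ is $\tau\tg^{2j-2}\le\tau^j$, and the odd ones vanish. So Doob's inequality handles the walks. The variable $x_p$ has weight $e^{-\tau U}$, where $2x^2/\pi^2\le U(x)\le x^2/2$ on its range. Since $\tg\le\tau^{-1/2}\le\pi/g$, comparison of sums with integrals bounds its moment of order $2r$ by $C_r\tau^{-r}$. This proves \eqref{eq:moments}.

Up to normalization, the partition function is a sum over families of clusters of products of nonnegative weights. The families compatible with $S$ contribute at most the whole sum. After dropping the condition $Dq_S=0$, Lemma \ref{lem:R} thus bounds the expectation in question by
\[
C^{|S|}\int(1+\rho_{z'}^6)\prod_{w\in S}\frac{m_w\,\vartheta(s_w)}{M_w}\,d\nu .
\]
The integrand depends only on the sites of $\bar S$, of which there are at most $81|S|$. At a site $w$, the density of $\nu$ with respect to $\nu_0$ is proportional to $e^{-C_0j_w\rho_w}$, where $j_w\le81$ is the number of sites within distance $1$ of $w$. By \eqref{eq:moments} and Jensen's inequality, the normalizing factor is at most $2$ for small $\tau$. These densities absorb $\prod_{w\in S}e^{C_0s_w}$. We arrive at the bound
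\[
C^{|S|}\int(1+\rho_{z'}^6)\prod_{w\in S}\Big(\vartheta(s_w)\,m_w\prod_{p\text{ at }w}e^{\tau U(x_p)}\Big)d\nu_0 .
\]
In this integral, each $x_p$ based in $S$ has the weight
\[
\exp\Big(-\int_0^\tau U(y_p(s))\,ds\Big)\le\frac1\tau\int_0^\tau e^{-\tau U(x_p+(d\xi(s))_p)}\,ds,
\]
by Jensen's inequality. Fix $\xi$ and one time $s$ for each such $p$, and take $x_p+(d\xi(s))_p$ modulo $2\pi/g$ as a new variable. This is a translation of a cyclic group, and it restores the measure $\nu_0$. On the slice $k=0$, where $x$ is fixed, simply use $m_w\le1$. The old $|x_p|$ exceeds the new one by at most $|(d\xi(s))_p|$. So the old $s_w$ is at most $C$ times the new $\sigma_w$, and our bound becomes
\[
C^{|S|}\int(1+\sigma_{z'})^6\prod_{w\in S}\vartheta(\sigma_w)\,d\nu_0 .
\]
Split $S$ into at most $9^4$ classes, within each of which the mutual distances exceed $4$. In each class the $\sigma_w$ are independent. H\"older's inequality finishes the proof, because $\norm{\vartheta(\sigma_w)}_{L^r(\nu_0)}\le C_r\tau$ by \eqref{eq:moments}.
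\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
At most $C^j$ connected sets of $j$ sites contain a given site. For small $\tau$, Lemma \ref{lem:cluster} is therefore summable over such sets, and it gives $\E_\kappa\rho_z^6\le C$ for all $z$. We estimate the three contributions to \eqref{eq:comparison} and \eqref{eq:O}, using $\tau\sum_k\norm{f_k^B}^2\le C[u,v]^2$.

\emph{The cosine term.} For $p$ at $z$ we have $1-\cos gy_p\le Cg^2\tau^{-2}s_z\le C\tau^2s_z$. So the last term of \eqref{eq:comparison} is at most $C\tau^2[u,v]^2$.

\emph{The local term.} For $p$ at $z$, the variable $Y_p$ is an odd function of $(x,\xi)$ within distance $1$ of $z$. It satisfies
\[
|Y_p|\le\sup_s|(d\xi(s))_p|+\tfrac16g^2|x_p|^3\le C(1+s_z)^{3/2},
\]
so $\E_\kappa Y_p^4\le C$. Let $p'$ be at $z'$, and condition on the open set. Unless some block comes within distance $1$ of both $z$ and $z'$, the product $Y_pY_{p'}$ has conditional mean zero, as we see by changing the signs in the blocks near $z$. For $|z-z'|>4$, such a block requires a cluster near $z$ with at least $(|z-z'|-4)/2$ sites. By Lemma \ref{lem:cluster} this has probability at most $Ce^{-2|z-z'|}$. Hence $|\E_\kappa Y_pY_{p'}|\le Ce^{-|z-z'|}$, and
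\[
\E_\kappa\Big(\tau\sum_{p,k}f^B_{p,k}Y_{p,k}\Big)^2\le C\tau^2\sum_k\norm{f_k^B}^2\le C\tau[u,v]^2 .
\]

\emph{The monopole term.} By the same change of signs,
\begin{equation}\label{eq:mono}
g^{-2}\,\E_\kappa\p q\psi^2=\sum_S\E_\kappa\big[1_{S\text{ is a cluster}}\,g^{-2}\p{q_S}\psi^2\big].
\end{equation}
Only sets $S$ that meet the support of $\psi$ contribute. Let $|S|=j$, and suppose first that $j\le L/8$. Then $S$ has diameter at most $2j$, does not wrap around the torus, and stays away from the first and last time slices. The equation $Dq_S=0$ says that the four components of $q_S$, with suitable signs, form a divergence free vector field. Testing it against the four coordinate functions shows that $\sum_{z\in S}q_z=0$. For any $z_0\in S$ it follows that
\[
\p{q_S}\psi^2=\Big(\sum_{z\in S}\p{q_z}{\psi_z-\psi_{z_0}}\Big)^2\le Cj^2\sum_{z\in S}|q_z|^2\sum_{|w-z_0|\le2j}|(\nabla_\Gamma\psi)_w|^2 .
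\]
If $j>L/8$, we use $\p{q_S}\psi^2\le\sum_S|q_z|^2\sum_S|\psi_z|^2$ instead. Since $\psi$ has mean zero on each time slice, we then have $\norm\psi\le CL\norm{\nabla_\Gamma\psi}\le Cj\norm{\nabla_\Gamma\psi}$.

In both cases, Lemma \ref{lem:cluster} shows that the sets with $j$ sites contribute at most $\tau^3(C\tau)^j\norm{\nabla_\Gamma\psi}^2$ to \eqref{eq:mono}, where powers of $j$ have been absorbed into $C^j$. By \eqref{eq:psi}, the sum over $j$ is at most $C\tau^3[u,v]^2$.

These three bounds prove \eqref{eq:goalT}, and hence \eqref{eq:goal}. By density and \eqref{eq:potentials}, we get $\V(P^\perp h)\le C\tau\norm h_1^2$.

For $N<\infty$, apply \eqref{eq:goal} to the dual model of Remark \ref{rema:dual}, which has the same $\gamma$. It states that $\tV((\dot A+d\phi,dA))\le C\tau[A,\phi]^2$. For $N=\infty$ the left side vanishes. Indeed, $E=gn$ then has increments $d^*\tilde\xi$ and satisfies $d^*E=0$, so that
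\[
\tilde J\big((\dot A+d\phi,dA)\big)=\int\p A{E(dt)}+\int\p{\dot A}E\,dt=0
\]
for smooth compactly supported $A$ and $\phi$. In either case, density and \eqref{eq:potentials} give $\tV(Ph)\le C\tau\norm h_1^2$.
\end{proof}

\begin{rema}
The dimension enters through $\sum_Sq_z=0$. In $2+1$ dimensions $q$ has top degree and obeys no conservation law. A cluster can then be charged, and \eqref{eq:mono} contains $\norm\psi^2$ in place of $\norm{\nabla_\Gamma\psi}^2$. This agrees with the generation of a mass found in \cite{GM}.
\end{rema}

\begin{proof}[Proof of Theorems \ref{thm:limit} and \ref{thm:photon}]
With Proposition \ref{prop:key} established, the theorems are Propositions \ref{prop:real} and \ref{prop:photon}.
\end{proof}

\section{Outlook}\label{sct:outlook}

The abelian Kogut--Susskind dynamics, magnetic term included, thus leads to a local quantum field theory in $3+1$ dimensions, and finitely many states per edge suffice. Three questions remain open here.

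\paragraph{Fixed coupling}
The bound \eqref{eq:W} shows that at fixed $g$ and $N$ the correlation functions have limit points as $a\to0$ and $aL\to\infty$. Because Theorem \ref{thm:limit} imposes no relation between the parameters, these limit points tend to the Maxwell values as $\gamma\to0$. We expect them to be exactly those of a Maxwell field, with a renormalized normalization and speed of light. Our error is uniform in the scale but does not decrease with it, so this would need a further argument.

\paragraph{Matter and perturbations}
Lemma \ref{lem:monotone} depends on the signs of the couplings. It does not apply to fermions, or to arbitrary small perturbations of the $\Z_N$ Hamiltonian, under which the photon is expected to survive \cite{HFB}. The estimate of \S\ref{sct:peierls} is much less sensitive to the form of the interaction.

\paragraph{Non-abelian groups}
For a semisimple group the coupling is expected to grow with the length scale. An analogue of Theorem \ref{thm:limit} should then hold only when $g$ tends to zero sufficiently fast compared with $a$. The interacting Yang--Mills limit would lie at the boundary of that regime.

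\end{document}
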